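\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\og}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\dist}{dist}
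\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\per}{per}

\title{Measure rigidity and equidistribution for uniformly expanding dynamics driven by dependent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compose volume-preserving $C^2$ diffeomorphisms of a closed manifold of any dimension along an arbitrary stationary ergodic process. Assuming that tangent subspaces expand on average conditionally on the past, we prove that volume is the only nonatomic equivariant family of measures determined by the past, and that every point outside a countable set equidistributes almost surely. No independence, Markov or mixing property of the process is needed, and there is no further condition on the Lyapunov spectrum. For an open set of pairs of torus diffeomorphisms, the hypothesis holds for \emph{every} ergodic process of positive entropy. This gives a nonlinear, non-commutative analogue of Host's theorem. We also treat noise that is not stationary. The proof rests on a product structure for tangent measures, and uses neither exponential drift nor sum-product estimates.
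\end{abstract}

\section{Introduction}

The orbits of one hyperbolic map can accumulate on a great variety of sets, whereas two unrelated maps tend to leave few sets or measures invariant. On the circle, Furstenberg \cite{F} proved that an infinite closed set invariant under $\times2$ and $\times3$ is everything, and Rudolph \cite{R} proved the corresponding statement for ergodic measures of positive entropy. Host \cite{Ho} found a pointwise form: almost every point for a $\times2$-ergodic measure of positive entropy equidistributes under $\times3$. For points with independent digits, such statements go back to Cassels and Schmidt. Host's theorem shows that independence can be replaced by the mere presence of entropy.

For non-commuting maps, equidistribution has mostly been studied at the level of independent digits. The homogeneous theory is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and to Benoist and Quint \cite{BQ}, and Prohaska and Sert \cite{PS} treated Markov chains. On surfaces, Brown and Rodriguez Hertz \cite{BR} classified hyperbolic stationary measures. Chung \cite{C} used their work to show that, for a uniformly expanding area-preserving random walk, every infinite orbit equidistributes on average. In higher dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} proved that expansion of all subspaces makes stationary measures invariant, and makes the nonatomic ergodic ones absolutely continuous if they have no zero exponent. Zero exponents are allowed in \cite{BEFR2} and by B\'enard and Zhang \cite{BZ}, under additional gap hypotheses.

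Here we remove independence from this theory, in every dimension. Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$, whose volume $m$ is normalized to have mass one.

\subsection{Main results}

Given maps $f_\alpha$ and a sequence $\og$ of indices, write $f^n_\og=f_{\og_{n-1}}\circ\cdots\circ f_{\og_0}$. We say that $x$ \emph{equidistributes along $\og$} if $\frac1n\sum_{k<n}\delta_{f^k_\og x}\to m$. We call $x$ \emph{periodic} if some nonempty composition of the maps fixes it.

\begin{theoremA}
Let $A_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $A_1=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. Let $f_0,f_1\in\Diff^2_m(\T^2)$ be sufficiently $C^1$-close to $A_0,A_1$, and let $x$ be a non-periodic point.
\begin{enumerate}[label=(\alph*)]
\item For every ergodic shift-invariant measure $P$ on $\{0,1\}^\Z$ of positive entropy, $x$ equidistributes along $P$-almost every $\og$.
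\item For every subshift $Y\subset\{0,1\}^\Z$ of positive topological entropy, $\{f^n_\og x:\og\in Y,\ n\ge0\}$ is dense.
\end{enumerate}
\end{theoremA}

The neighborhood does not depend on $P$. The entropy assumption cannot be omitted, as a constant sequence shows. In (b) the admissible words need not contain any semigroup, since $Y$ may be minimal.

For a subspace $V\subset T_xM$, let $J(f,V)$ be the Jacobian of $D_xf$ restricted to $V$. Call $V$ \emph{proper} if $0<\dim V<d$. A tuple $(f_\alpha)_{\alpha\in\cA}$, with $\cA$ finite, is \emph{uniformly expanding} if for some $N$ the average of $\log J(f^N_\og,V)$ over all words of length $N$ is positive for every proper $V$. On a surface this is the condition of \cite{C}.

\begin{theoremB}
For every uniformly expanding tuple in $\Diff^2_m(M)$ there is $h_0<\log|\cA|$ such that both conclusions of Theorem A hold for all ergodic measures, and all subshifts, of entropy greater than $h_0$.
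\end{theoremB}

This applies to the perturbed standard maps and the action on a character variety studied in \cite{C}. By Furstenberg's theorem on random matrix products, it also applies to conservative $C^1$-small perturbations of any finite subset of $\mathrm{SL}(d,\Z)$ that generates a Zariski dense subgroup.

\subsection{Uniform expansion}

Let $\cA$ be a compact metric space and let $\alpha\mapsto f_\alpha\in\Diff^2_m(M)$ be continuous. Let $P$ be an ergodic measure for the shift $\sigma$ on $\Omega=\cA^\Z$. Denote by $\cF_n$ the $\sigma$-algebra generated by the $\og_k$ with $k<n$, so that $\cF_0$ is the past. Put $f_\og=f_{\og_0}$ and $F(\og,x)=(\sigma\og,f_\og x)$.

\begin{definition}
The process $P$ is \emph{uniformly expanding} if $\int\Phi_N\,dP>0$ for some $N$, where
$$\Phi_N=\min_{V\text{ proper}}\E\big[\log J(f^N_\og,V)\,\big|\,\cF_0\big].$$
\end{definition}

The minimum is over all base points as well, and is computed with a regular conditional distribution. We allow $\Phi_N$ to be negative for many pasts.

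\begin{definition}
A \emph{stationary family} is an $\cF_0$-measurable family of probability measures $\nu_\og$ on $M$ with $(f_\og)_*\nu_\og=\nu_{\sigma\og}$ almost surely. A \emph{finite stationary set} is an $\cF_0$-measurable family of nonempty finite sets with $f_\og X_\og=X_{\sigma\og}$ almost surely.
\end{definition}

For independent letters, stationary families are the limit measures attached to stationary measures.

\begin{theoremC}
Let $P$ be uniformly expanding.
\begin{enumerate}[label=(\alph*)]
\item A stationary family without atoms is almost surely equal to $m$.
\item Up to null sets there are at most countably many finite stationary sets. Every stationary family is a convex combination of $m$ and the uniform measures on these sets.
\end{enumerate}
\end{theoremC}

\begin{theoremD}
Let $P$ be uniformly expanding and $x\in M$. For almost every $\og$, either
\begin{enumerate}[label=(\roman*)]
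\item the sequence $F^k(\og,x)$ equidistributes with respect to $P\times m$, or
\item $f^k_\og x=x$ for a set of $k$ of positive lower density.
\end{enumerate}
For all $x$ outside a countable set, (i) holds almost surely.
\end{theoremD}

If the expansion holds for every past, stationarity can be given up too.

\begin{theoremE}
Let $P$ be any Borel probability measure on $\cA^\N$. Suppose there are $N$ and $c>0$ such that, for every $n$, almost surely
$$\E\big[\log J(f^N_{\sigma^n\og},V)\,\big|\,\og_0,\dots,\og_{n-1}\big]\ge c\qquad\text{for all proper }V.$$
Then for every nonatomic probability measure $\rho$ on $M$, almost surely $(f^n_\og)_*\rho\to m$ along a set of $n$ of density one. Every point outside a countable set has almost surely a dense orbit.
\end{theoremE}

For instance, the letters of a uniformly expanding tuple may be chosen by an adversary who sees the whole history and may pick, at each step, any distribution close enough to the uniform one. For independent letters, Theorems C and D specialize to the usual classification of stationary measures and orbit closures, with no hyperbolicity or gap assumption (Corollary \ref{iid}). We obtain no rates, and we do not address the convergence without Ces\`aro averages proved in \cite{BZ}.

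\subsection{Method and related work}

We magnify $\nu_\og$ around a typical point. Magnification commutes with the derivative, so the tangent measures carry an action of $\Z^2$. An entropy argument then shows that they are products along the Oseledets splitting. But a tangent measure depends only on the past, while the splitting also depends on the future. Comparing two futures forces the tangent measure to be a Dirac mass or Lebesgue measure.

Several ingredients are borrowed. Distributions of tangent measures and their Palm property come from M\"orters and Preiss \cite{MP} and Hochman \cite{H}, and were applied to Host's theorem in \cite{HS}. The product structure is an analogue of results of Barreira, Pesin and Schmeling \cite{BPS} and Einsiedler and Katok \cite{EK}. Extracting translation invariance from the freedom in the random word is the idea of \cite{BQ}. Negative powers of the distance serve as Margulis functions as in \cite{DKK,C}. The contraction of negative Sobolev norms is due, for independent letters, to DeWitt and Dolgopyat \cite{DD}, and the passage from positive dimension to full dimension to volume follows the outline of \cite{BFLM,BZ}. Finally, the abstract skew product theorem of \cite{BR} already allows dependent noise: on surfaces it gives the SRB property for nonatomic hyperbolic families whose stable direction is not determined by the past. We prove everything we use beyond standard ergodic theory and analysis.

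\begin{itemize}
\item Section \ref{pos} derives the estimates on subspaces and on pairs of points.
\item Section \ref{rig} proves Theorem C(a).
\item Section \ref{equi} proves Theorems C(b), D and E.
\item Section \ref{ver} verifies uniform expansion for Theorems A and B.
\end{itemize}

\section{Positive exponent}\label{pos}

Logarithms are to base $2$. We write $x_n=f^n_\og x$, and fix $\Lambda\ge1$ such that all $f_\alpha^{\pm1}$ are $2^\Lambda$-Lipschitz. The $C^2$ norm of $f^n_\og$ grows at most exponentially, so for some $C$ and all $n\ge1$,
\begin{equation}\label{lin}
\dist(x_n,y_n)\ge\tfrac12\,|D_xf^n_\og(\exp_x^{-1}y)|\qquad\text{if }\dist(x,y)\le2^{-Cn}.
\end{equation}
Since volume is preserved, covectors satisfy
\begin{equation}\label{cov}
|(D_xf)^{-T}\xi|=J(f,\ker\xi)\,|\xi|.
\end{equation}
We will also use that, for any shift-invariant measure, \emph{$\sigma^n$-invariant functions are $\cF_0$-measurable}. Indeed, for such $g\in L^2$ the functions $\E[g|\cF_{kn}]=\E[g|\cF_0]\circ\sigma^{kn}$ have constant norm and converge to $g$.

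\begin{lemma}
Let $P$ be uniformly expanding and $n$ large. Each ergodic component of $\sigma^n$, read as a process of blocks of length $n$, is uniformly expanding with $N=1$.
\end{lemma}

\begin{proof}
By the chain rule, $\log J(f^n_\og,V)\ge\frac1N\sum_{k<n}\log J(f^N_{\sigma^k\og},Df^k_\og V)-C$. Conditioning the $k$-th term on $\cF_k$ gives $\Phi_n\ge\frac1N\E[\sum_{k<n}\Phi_N\circ\sigma^k|\cF_0]-C$. There are finitely many components, and they belong to $\cF_0$. The mean of $\sum_{k<n}\Phi_N\circ\sigma^k$ on each of them is $n\int\Phi_N\,dP$, because $\sigma$ permutes them cyclically. So $\Phi_n$ has positive mean on each component when $n$ is large.
\end{proof}

Stationary families and finite stationary sets restrict to the components, and are determined by their restriction to any one of them. Conclusion (i) of Theorem D passes from the blocks to $P$ by applying $F^k$, $0\le k<n$. Hence \emph{we assume $N=1$ in proving Theorems C and D}. Put
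$$\ld=\tfrac15\int\Phi_1\,dP,\qquad\psi=\Phi_1-\ld,\qquad\psi^{(n)}=\sum_{k<n}\psi\circ\sigma^k,\qquad G_n=\{\psi^{(n)}\ge3\ld n\}.$$
Since $\int\psi\,dP=4\ld$, almost every $\og$ belongs to $G_n$ for all large $n$. No rate is available for this. What matters is that $G_n$ depends on the noise alone.

\begin{proposition}\label{ld}
There are $a_0\in(0,1]$ and $\kappa>0$ such that for $0<a\le a_0$, all $n$ and all proper $V$,
\begin{gather}
\E\big[J(f_\og,V)^{-a}\,\big|\,\cF_0\big]\le2^{-a(\psi+\ld/2)},\label{mom}\\
P\big(G_n\cap\{J(f^n_\og,V)\le2^{2\ld n}\}\,\big|\,\cF_0\big)\le2^{-\kappa n}.\label{dev}
\end{gather}
In particular, $\liminf\frac1n\log J(f^n_\og,V)\ge2\ld$ almost surely, for any random proper $V$ that is independent of $\og$ conditionally on $\cF_0$.
\end{proposition}

\begin{proof}
As $\log J$ is bounded, the left side of \eqref{mom} is at most $2^{-a\Phi_1+Ca^2}$. Thus $2^{a\psi^{(n)}}J(f^n_\og,V)^{-a}$ is a supermartingale. Markov's inequality gives \eqref{dev} with $\kappa=a_0\ld$, and the last claim follows by Borel--Cantelli.
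\end{proof}

The next lemma replaces the usual iteration of a Margulis inequality. Given $a$ and $C_0>0$, define
$$\Xi=C_0\sum_{k\ge0}2^{-a\psi^{(k)}\circ\sigma^{-k}}.$$
This function is finite almost surely, and $\Xi\circ\sigma=2^{-a\psi}\Xi+C_0$.

\begin{lemma}\label{rec}
Let $Y_n\ge0$ be finite and adapted to a filtration $\cG_n\supset\cF_n$, with
$\E[Y_{n+1}|\cG_n]\le2^{-a\psi\circ\sigma^n}Y_n+C_0$. Put $\Xi_n=\Xi\circ\sigma^n+2^{-a\psi^{(n)}}Y_0$.
\begin{enumerate}[label=(\alph*)]
\item $\E[Y_n/\Xi_n]\le1$ for all $n$.
\item If $\log Y_n$ has bounded increments, then almost surely the upper density of $\{n:Y_n>K\}$ tends to $0$ as $K\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Xi_{n+1}=2^{-a\psi\circ\sigma^n}\Xi_n+C_0$, which is $\cG_n$-measurable. With $R_n=Y_n/\Xi_n$ and $b_n=C_0/\Xi_{n+1}\in(0,1]$, this gives
$$\E[R_{n+1}|\cG_n]\le(1-b_n)R_n+b_n.$$
Since $R_0\le1$, (a) follows. For $K\ge1$, the nonnegative process $\ln(K+R_n)$ has bounded increments in case (b). By Jensen's inequality its conditional drift is at most $b_n(1-R_n)/(K+R_n)$. The law of large numbers for martingales yields
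$$\limsup\frac1n\sum_{k<n}b_k1_{R_k\ge K}\le\frac2K.$$
Now $\Xi_n-\Xi\circ\sigma^n\to0$, so by the ergodic theorem $\Xi_n$ is bounded outside a set of times of arbitrarily small density. This proves (b).
\end{proof}

\begin{lemma}\label{pairs}
Let $a=a_0$. For a suitable $C_0$ and any $x\ne y$, the sequence $Y_n=\dist(x_n,y_n)^{-a}$ satisfies the hypotheses of Lemma \ref{rec}. For any stationary families $\nu,\nu'$,
\begin{equation}\label{pair}
\E\Big[\frac1\Xi\iint_{x\ne y}\dist(x,y)^{-a}\,d\nu_\og(x)\,d\nu'_\og(y)\Big]\le1.
\end{equation}
\end{lemma}

\begin{proof}
For very close points, use \eqref{mom} for the line joining them; the factor $2^{-a\ld/2}$ absorbs the linearization error. For other pairs, $Y_1$ is bounded. To get \eqref{pair}, sample $(x,y)$ from $\nu_\og\times\nu'_\og$, let $\cG_n$ be generated by $\cF_n$ and $(x,y)$, and put $Y_n=0$ if $x=y$. The law of $(Y_n,\Xi\circ\sigma^n)$ does not depend on $n$, and $\Xi_n/(\Xi\circ\sigma^n)\to1$. Truncate $Y_n/\Xi_n$ and let $n\to\infty$ in Lemma \ref{rec}(a).
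\end{proof}

\section{Measure rigidity}\label{rig}

Fix a stationary family $\nu$ without atoms. The measure $\bar\nu=\int\delta_\og\times\nu_\og\,dP$ is $F$-invariant, and we do not assume that it is ergodic. The proof of Theorem C(a) has four steps.
\begin{enumerate}[label={\bf Step \arabic*:},leftmargin=*]
\item At most scales, $\nu_\og$ looks like a Dirac mass or like Lebesgue measure (Proposition \ref{dich}).
\item The Dirac scales have density zero (Proposition \ref{full}).
\item $\nu_\og$ is absolutely continuous.
\item Its density is constant.
\end{enumerate}

\subsection{Tangent measures}

Every probability measure $\rho$ on $M$ satisfies
\begin{equation}\label{doub}
\int\frac{\rho(B(x,R))}{\rho(B(x,r))}\,d\rho(x)\le C(R/r)^d\qquad(0<r\le R).
\end{equation}
To see this, write the left side as $\int\!\int_{B(y,R)}\rho(B(x,r))^{-1}d\rho(x)\,d\rho(y)$ and cover $B(y,R)$ by balls of radius $r/2$. Each contributes at most $1$.

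Let $\vartheta(v)=\max(1-|v|,0)$, and for $s\in\N$ define
$$j_s(\og,x)=-\log\int\vartheta\big(2^s\dist(x,y)\big)\,d\nu_\og(y).$$
This is nondecreasing in $s$, and
\begin{equation}\label{js}
\tfrac12\nu_\og(B(x,2^{-s-1}))\le2^{-j_s}\le\nu_\og(B(x,2^{-s})),\qquad\int2^{j_s}\,d\bar\nu\le C2^{ds}.
\end{equation}

Let $\mu_s(\og,x)$ be the image, under $y\mapsto2^s\exp_x^{-1}y$, of the restriction of $\nu_\og$ to a small ball of fixed radius around $x$. Radon measures on $T_xM$ are considered up to a positive factor, and normalized by $\mu(\vartheta)=1$ when necessary. Let $Q_T$ be the law of $(\og,x,\mu_s)$, where $(\og,x)$ has law $\bar\nu$ and $s$ is uniform in $\{1,\dots,T\}$. By \eqref{doub}, these laws are tight for the vague topology. Let $Q$ be any limit point as $T\to\infty$. Write $\mu^v(\cdot)=\mu(\cdot+v)$ and $B_r=B(0,r)$. Then $Q$ has the following properties.

\begin{enumerate}[label=(Q\arabic*)]
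\item $\E[\mu(B_R)/\mu(B_r)]\le C(R/r)^d$ for $r\le R$. Hence almost surely $0\in\supp\mu$, and $\mu(B_r)$ is bounded above and below polynomially as $r\to\infty$ and $r\to0$ respectively.
\item $Q$ is invariant under the map $Z$ that dilates $\mu$ by $2$, and under $\hat F(\og,x,\mu)=(\sigma\og,f_\og x,(D_xf_\og)_*\mu)$.
\item Conditionally on $\cF_0$, the pair $(x,\mu)$ is independent of $\og$.
\item If $\Psi(\og,x,\mu,v)\ge0$ is measurable and homogeneous of degree $-1$ in $\mu$, then
$$\E\int\Psi(\og,x,\mu,v)\,d\mu(v)=\E\int\Psi(\og,x,\mu^v,-v)\,d\mu(v).$$
\item The function $c=-\log\mu(\vartheta\circ D_xf_\og)$ is integrable and has mean zero.
\end{enumerate}

Property (Q1) is the limit of \eqref{doub}. For (Q2), note that $Z$ shifts $s$ by one, and that $f_\og$ converges to $D_xf_\og$ in the magnified charts. Property (Q3) holds for $Q_T$. It passes to the limit because the marginal on $\Omega$ is always $P$, so conditional expectations may be approximated in $L^1(P)$ by continuous functions of the past.

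Before the limit is taken, the two sides of (Q4) are the same integral against $\nu_\og\times\nu_\og$ with the two points interchanged, up to a change of chart that converges to a translation. Suppose that $\Psi$ is continuous and bounded for normalized $\mu$, and is supported where $|v|$ and the ratios of $\mu(B_{|v|+2})$ to $\mu(\vartheta)$ and to $\mu^v(\vartheta)$ are bounded. Then both inner integrals are bounded continuous functions, and the identity passes to the limit. These $\Psi$ suffice, since $0$ and $\mu$-almost every $v$ lie in $\supp\mu$.

Finally, $c$ is the limit in law of $j_s\circ F-j_s$. These functions have mean zero and are uniformly integrable by \eqref{doub}, which gives (Q5).

We record two consequences of (Q4).
\begin{enumerate}[label=(P\arabic*)]
\item A property that almost surely holds for $\mu^v$ at $\mu$-almost every $v$ holds almost surely for $\mu$. Take for $\Psi$ the indicator of its failure, multiplied by $1_{B_1}(v)/\mu(B_1)$.
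\item Let $K\subset T_xM$ be a parallelepiped depending on $(\og,x)$, let $u$ be uniform in $K$, and put $\mu'=\mu^{-u}$. Given $(\og,x,\mu')$, the point $u$ has law $\mu'|_K/\mu'(K)$. To check this against a test function $g$, apply (Q4) to
$$\Psi=\frac1{|K|}\int_K\frac{1_K(u+v)\,g(\mu^{-u},u)}{\mu(K-u)}\,du$$
and translate the variable $u$ by $v$.
\end{enumerate}

\subsection{Product structure}

Let $T_xM=E_1\oplus\cdots\oplus E_l$ be the Oseledets splitting for $\bar\nu$, with exponents $\chi_1>\dots>\chi_l$ depending on $(\og,x)$. The Birkhoff sums of $c$ under $\hat F$ are $c^{(n)}=-\log\mu(\vartheta\circ Df^n_\og)$, for $n\in\Z$. Let $\bar c$ be the common limit of $c^{(n)}/n$ as $n\to\pm\infty$.

\begin{proposition}\label{prod}
Almost surely, $\mu=\mu_1\times\cdots\times\mu_l$ for some measures $\mu_i$ on $E_i$.
\end{proposition}

\begin{proof}
We work conditionally on $(\og,x)$. This preserves (Q4) and the invariance under $Z$. Choose an orthonormal basis of each $E_i$. For $b\in\Z^l$ let $K_b$ be the product of the cubes of side $2^{-b_i}$ in $E_i$. Let $h_b(\mu)$ be the average of $-\log\mu(K_b-u)$ over $u\in K_b$, which is finite by (Q1), and put
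$$H(b)=\E[h_b-h_0\mid\og,x].$$

If $b\le b'$, then $K_b$ is tiled by translates of $K_{b'}$, and the position of $u$ within its tile is uniform. By (P2), $h_{b'}-h_b$ is an average of the information function of this tiling for $\mu'|_{K_b}/\mu'(K_b)$, and $H(b')-H(b)$ is its mean entropy. This information function is $O(|b'-b|)$ in $L^2$. Moreover, if $p,p'\ge0$ have disjoint supports, then
\begin{equation}\label{mi}
H(b+p)+H(b+p')-H(b)-H(b+p+p')\ge0,
\end{equation}
since this is the mean mutual information of two tilings.

Let $e_k=(1,\dots,1,0,\dots,0)$, with $k$ ones, and $\delta_k(b)=H(b+e_k)-H(b)$. By $Z$-invariance, $\delta_l$ is constant. Hence each $\delta_k$ is invariant under adding $e_l$. By \eqref{mi}, $\delta_k(b)$ is nonincreasing in $b_i$ for $i>k$. It is nondecreasing in $b_i$ for $i\le k$, by \eqref{mi} and the formula $\delta_k(b)=\delta_l-[H(b+e_l)-H(b+e_k)]$. Therefore
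$$\delta_k(b+w)\ge\delta_k(b)\qquad\text{whenever }w_1\ge\dots\ge w_l,$$
as one sees by subtracting $w_ke_l$ from $w$.

Take $w=\sum_kt_ke_k$, with $t_k=\lfloor n(\chi_k-\chi_{k+1})\rfloor$ for $k<l$ and $t_l=\lfloor n\chi_l\rfloor$. Thus $w=n\chi+O(1)$. Go from $b$ to $b+w$, and from $b-w$ to $b$, by adding the $e_k$ one at a time. In the first path each increment along $e_k$ is at least $\delta_k(b)$. In the second it is at most $\delta_k(b-e_k)$. So
\begin{equation}\label{conv}
H(b+w)+H(b-w)-2H(b)\ge\sum_{k<l}t_k\big(\delta_k(b)-\delta_k(b-e_k)\big),
\end{equation}
and all terms on the right are nonnegative.

Fix $\ep>0$. By Oseledets' theorem, with probability tending to one, the image of $K_{\pm w}-u$ under $Df_\og^{\pm n}$ lies between the balls of radii $2^{-\ep n}$ and $2^{\ep n}$. By (Q1) and the $\hat F$-invariance of $Q$, it follows that
$$-\log\mu(K_{\pm w}-u)=c^{(\pm n)}+O(\ep n)$$
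with probability tending to one. The $L^2$ bound above now shows that $(h_{\pm w}-h_0)/n\to\pm\bar c$ in $L^1(Q)$. Hence the left side of \eqref{conv} is $o(n)$ in probability.

We conclude that $\delta_k(b)=\delta_k(b-e_k)$ for all $b$ and $k$. Thus $H$ is affine on every plane parallel to $e_k$ and $e_l$, and \eqref{mi} is an equality when $p$ is a multiple of $e_k$ and $p'$ is a multiple of $e_l-e_k$. This says that $\mu$, restricted to $K_b-u$, is a product with respect to $(E_1\oplus\dots\oplus E_k)\oplus(E_{k+1}\oplus\dots\oplus E_l)$. Let all $b_i\to-\infty$, and then let $k$ vary.
\end{proof}

\subsection{Comparison of two futures}

Let $S$ be the linear span of $\supp\mu$, and $L=\{v:\mu^v\text{ is proportional to }\mu\}$. Polynomial growth forces $\mu^v=\mu$ for $v\in L$, so $L$ is a closed subgroup. If it were disconnected, the distance from its identity component to the other components would be doubled by $Z$. This is impossible by recurrence, so $L$ is a subspace of $S$. By Proposition \ref{prod}, $L=\bigoplus L_i$ and $S=\bigoplus S_i$ with $L_i\subset S_i\subset E_i$.

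Write $E^{<0}$, $E^{\le0}$, and so on, for the sums of the $E_i$ whose exponents have the indicated sign. Let $\cG$ be the $\sigma$-algebra generated by $\cF_0$, $x$ and $\mu$.

\begin{lemma}\label{two}
The subspaces $W_-=L+(S\cap E^{<0})$ and $W_0=L+(S\cap E^{\le0})$ are $\cG$-measurable.
\end{lemma}

\begin{proof}
Let $(U,V)$ be $(E^{\ge0},E^{<0})$ or $(E^{>0},E^{\le0})$. The space $U$ is determined by backward growth, so it is $\cG$-measurable. Sample two futures independently given $\cG$. They give two complements $V$ and $V'=\{v+\Gamma v:v\in V\}$ of $U$, where $\Gamma:V\to U$ is linear. We have $\mu=\tau\times\beta$ on $U\oplus V$, and $\mu=\tau'\times\beta'$ on $U\oplus V'$.

Compare the conditional measures of $\mu$ on the cosets $v+U$. For $\beta$-almost every $v$, the measure $\tau$ is proportional to the translate of $\tau'$ by $\Gamma v$. By continuity this holds for every $v\in\supp\beta$, including $v=0$. Hence $\Gamma v\in L$ for all $v\in\supp\beta$, and so for all $v\in S\cap V$. Since $S\cap V'=(1+\Gamma)(S\cap V)$, we obtain $L+(S\cap V)=L+(S\cap V')$. A random variable that equals its conditionally independent copy is $\cG$-measurable.
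\end{proof}

\begin{proposition}\label{dich}
Almost surely, $\mu$ is the Dirac mass at $0$ or Lebesgue measure.
\end{proposition}

\begin{proof}
The ergodic theorem for $Z$ gives $Z$-invariant functions $\gamma_i$ with $\log\mu_i(B_{2^t})=\gamma_it+o(|t|)$ as $t\to\pm\infty$. By the product structure,
$$\bar c=\sum_i\chi_i\gamma_i.$$
Translation invariance gives $\gamma_i\ge\dim L_i$. A Radon measure on $S_i$ has local dimension at most $\dim S_i$ almost everywhere, so (P1) gives $\gamma_i\le\dim S_i$. For $W=W_-$ and for $W=W_0$ we deduce
\begin{equation}\label{key}
\bar c\ \ge\ \sum_{\chi_i>0}\chi_i\dim L_i+\sum_{\chi_i<0}\chi_i\dim S_i\ =\ \lim_{n\to\infty}\frac1n\log J(f^n_\og,W).
\end{equation}

The right side vanishes if $W$ is $0$ or $T_xM$. Otherwise it is positive, by Lemma \ref{two}, (Q3) and Proposition \ref{ld}. But $\E\bar c=0$ by (Q5). So almost surely neither $W_-$ nor $W_0$ is proper, and \eqref{key} is an equality. That is, $\gamma_i=\dim L_i$ when $\chi_i>0$, and $\gamma_i=\dim S_i$ when $\chi_i<0$.

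If $W_0=0$, then all $\gamma_i$ vanish. Suppose $W_0=T_xM$. Then $L$ contains $E^{>0}$, which is nonzero by Proposition \ref{ld}. Hence $W_-=T_xM$ too, and $\gamma_i=\dim E_i$ for all $i$. So $\Delta=\sum\gamma_i$ is either $0$ or $d$.

Now $\Delta$ is the Birkhoff average under $Z$ of the nonnegative function $\log(\mu(B_1)/\mu(B_{1/2}))$. Where $\Delta=0$, this function vanishes along the whole $Z$-orbit, and $\mu$ is a Dirac mass.

Since $\Delta=\lim_{R\to\infty}\log\mu(B_R)/\log R$, the event $\{\Delta=d\}$ is invariant under translations of $\mu$ as well as under $Z$. So we may compute the entropies $H$ conditionally on this event. We get $\delta_l=\lim_{t\to\infty}H(te_l)/t=d$. This is the largest possible entropy for a tiling by $2^d$ pieces. Hence at every level all pieces have equal mass, and $\mu$ is Lebesgue measure.
\end{proof}

In both cases $c=0$. As $Q$ was an arbitrary limit point, we have proved
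\begin{equation}\label{steady}
\lim_{T\to\infty}\frac1T\sum_{s\le T}\int|j_s\circ F-j_s|\,d\bar\nu=0.
\end{equation}

\subsection{Elimination of the Dirac scales}

Long runs of Dirac scales could still alternate with long runs of Lebesgue scales. We show that the dynamics would move the end of a Dirac run at a definite speed, contradicting \eqref{steady}.

\begin{proposition}\label{full}
As $T\to\infty$, $j_T/T\to d$ in $\bar\nu$-probability.
\end{proposition}

\begin{proof}
Since $\nu_\og$ has no atoms, \eqref{pair} and \eqref{js} show that almost surely
$$a_0s/2\le j_s\le(d+1)s\qquad\text{for all large }s.$$
Put $C_1=\lceil4(d+1)/a_0\rceil$. Choose $\theta>0$ so small that $\theta(\Lambda+\ld)\le1/2$ and that \eqref{lin} applies whenever $\dist(x,y)\le2^{-s}$ and $n\le\theta C_1s$. Put $\eta=\min(a_0,\kappa\theta)/5$.

Choose $(\og,x)$ according to $\bar\nu$ and $s$ uniformly in $\{1,\dots,T\}$. Let $\ell$ be the least positive integer with
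$$j_{s+\ell}>j_s+\eta\ell.$$
With probability tending to one as $T\to\infty$, we have $\ell\le C_1s$. We claim that
\begin{equation}\label{claim}
\lim_{\ell_0\to\infty}\limsup_{T\to\infty}\mathrm{Prob}(\ell>\ell_0)=0.
\end{equation}
Suppose that $\ell_0<\ell\le C_1s$, with $\ell_0$ large. Put $t=\lfloor\theta\ell\rfloor$ and $s_1=s+\ell-\lfloor\ld t\rfloor$. These numbers depend only on the past, $x$ and $s$.

\emph{A lower bound.} Suppose $\dist(x_t,y_t)<2^{-s_1}$. Then $\dist(x,y)<2^{-s-1}$ by the choice of $\theta$. By \eqref{lin}, either $\dist(x,y)<2^{-s-\ell-1}$, or the line from $x$ to $y$ is expanded by $Df^t_\og$ by a factor at most $2^{\ld t+2}\le2^{2\ld t}$. Apply \eqref{dev} for each $y$, and then Markov's inequality. On $G_t$, outside an event of conditional probability at most $2^{-\kappa t/2}$, we get
$$\nu_{\sigma^t\og}(B(x_t,2^{-s_1}))\le\nu_\og(B(x,2^{-s-\ell-1}))+2^{-\kappa t/2}\nu_\og(B(x,2^{-s-1})).$$
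Since $\kappa t/2\ge\eta\ell$, it follows from \eqref{js} that
\begin{equation}\label{low}
j_{s_1}\circ F^t\ge j_s+\eta\ell-2.
\end{equation}

\emph{An upper bound.} Call a scale $s'$ \emph{steady} at $(\og,x)$ if $|j_{s'}\circ F^n-j_{s'}|\le\eta\ld n/4$ for all $n\ge1$. By \eqref{steady} and the maximal ergodic inequality, the expected proportion of unsteady scales up to $(1+C_1)T$ tends to zero. Now apply the Hardy--Littlewood maximal inequality in the variable $s$. With probability tending to one, every interval $[s,s+u]$ with $1\le u\le C_1T$ contains at most $\ld\theta u/8$ unsteady scales.

In that case there is a steady $s'\in[s_1,s_1+\ld t/2]$. We have $s'\le s+\ell-\ld t/2+1<s+\ell$, so the minimality of $\ell$ gives
$$j_{s_1}\circ F^t\le j_{s'}\circ F^t\le j_s+\eta(s'-s)+\eta\ld t/4\le j_s+\eta\ell-\eta\ld t/4+1.$$
This contradicts \eqref{low} when $\ell_0$ is large. Almost every $\og$ lies in $G_t$ for all large $t$, so \eqref{claim} follows.

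If $\mu_s$ is close enough to a Dirac mass, then $\ell>\ell_0$. Hence every limit point $Q$ is carried by Lebesgue measures. By uniform integrability, the Ces\`aro averages of $\int(j_{s+1}-j_s)\,d\bar\nu$ tend to $d$, so $\int j_T\,d\bar\nu=dT+o(T)$. By \eqref{js}, the positive part of $j_T-dT$ is bounded in $L^1$. The proposition follows.
\end{proof}

\subsection{Energy estimates}

For $0<a\le a_0$ let $I_a(\rho)=\iint\dist(x,y)^{a-d}\,d\rho\,d\rho$.

\begin{lemma}\label{riesz}
For every $0<a\le a_0$, almost surely $I_a(\nu_\og)<\infty$.
\end{lemma}

\begin{proof}
We first show that any $\cF_0$-measurable measure $\rho$ of mass at most one satisfies
\begin{equation}\label{ly}
\E[I_a((f_\og)_*\rho)\mid\cF_0]\le2^{-a\psi}I_a(\rho)+C_0.
\end{equation}
Fix $\ep>0$. Take smooth functions $\zeta_i\ge0$ with $\sum\zeta_i^2=1$, supported in very small balls with centers $z_i$. Use normal coordinates at $z_i$, and let $D_i=D_{z_i}f_\og$. The sum $\sum_i\zeta_i(x)\zeta_i(y)$ is at most $1$ and is close to $1$ near the diagonal. So
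$$I_a((f_\og)_*\rho)\le(1+\ep)\sum_i\iint|D_i(x-y)|^{a-d}\,d(\zeta_i\rho)\,d(\zeta_i\rho)+C_\ep.$$
As $|\det D_i|=1$, the $i$-th term is a constant multiple of $\int|D_i^{-T}\xi|^{-a}|\widehat{\zeta_i\rho}(\xi)|^2\,d\xi$. By \eqref{cov} and \eqref{mom}, the conditional mean of the sum is at most $2^{-a(\psi+\ld/2)}(1+\ep)I_a(\rho)$. For small $\ep$ this gives \eqref{ly}.

Now let $T=\lceil2\Lambda n\rceil$ and $0<\ep<a\ld/(2\Lambda)$. Restrict $\nu_\og$ to $\{j_T\ge(d-\ep)T\}$, and spread each point uniformly over the ball of radius $2^{-T-2}$ around it. By \eqref{js}, the resulting measure $\rho$ has density at most $C2^{\ep T}$. Hence $2^{-a\psi^{(n)}}I_a(\rho)\to0$ almost surely. By \eqref{ly} and Lemma \ref{rec}(a), the random variables $I_a((f^n_\og)_*\rho)$ form a tight sequence.

By Proposition \ref{full}, the discarded mass tends to zero in probability. The spreading moves points at time $n$ by at most $2^{-\Lambda n}$. So the weak distance from $(f^n_\og)_*\rho$ to $\nu_{\sigma^n\og}$ tends to zero in probability. The law of $\nu_{\sigma^n\og}$ does not depend on $n$, and $I_a$ is lower semicontinuous. The lemma follows.
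\end{proof}

To go further we need an estimate whose losses are summable over scales. Let $g_r(x,y)=\pi^{-d/2}r^{-d}e^{-\dist(x,y)^2/r^2}$. For a probability measure $\rho$ and a Borel set $A$, define
$$q_r(\rho)=\iint g_r\,d\rho\,d\rho,\qquad\per_r(A)=\iint g_r(x,y)\,|1_A(x)-1_A(y)|^2\,dm\,dm.$$

\begin{lemma}\label{trans}
There are $\delta,\ep_0>0$ with the following property. Let $r$ be small, $n=\lfloor\delta\log(1/r)\rfloor$ and $r'=2^{-\ld n}r$. Let $\rho$ and $A$ be $\cF_0$-measurable. On $G_n$, outside an event of probability at most $r^{\ep_0}$,
\begin{align}
q_{r'}((f^n_\og)_*\rho)&\le(1+r^{\ep_0})\,q_r(\rho)+r^{\ep_0}q_{r^2}(\rho)+r,\label{t1}\\
\per_{r'}(f^n_\og A)&\ge(1-r^{\ep_0})\per_r(A)-Cr^{3/2}.\label{t2}
\end{align}
\end{lemma}

\begin{proof}
Choose $\zeta_i$ as before, now supported in balls of radius $r^{1/8}$ with bounded overlap, and with $|\nabla^k\zeta_i|\le Cr^{-k/8}$ for $k\le2$. Let $f$ be $f^n_\og$ or the identity, $D_i=D_{z_i}f$, and $r^2\le t\le r$. Put $k_i(\xi)=\exp(-\pi^2t^2|D_i^{-T}\xi|^2)$. For $\delta$ small, we claim that
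\begin{align}
q_t(f_*\rho)&=(1+O(r^{1/16}))\sum_i\int k_i\,|\widehat{\zeta_i\rho}|^2\,d\xi+O(r^2),\label{f1}\\
\per_t(fA)&=(2+O(r^{1/16}))\sum_i\int(1-k_i)\,|\widehat{\zeta_i1_A}|^2\,d\xi+O(r^{3/2}).\label{f2}
\end{align}

Pairs with $\dist(fx,fy)>t\log(1/r)$ contribute $O(r^2)$. For the remaining pairs, $\sum_i\zeta_i(x)\zeta_i(y)=1+O(r)$. On the support of $\zeta_i$ we have
$$\dist(fx,fy)=\big(1+O(2^{Cn}r^{1/8})\big)\,|D_i(x-y)|.$$
So we may insert the factor $\zeta_i(x)\zeta_i(y)$ and replace $g_t(fx,fy)$ by the Euclidean Gaussian in $D_i(x-y)$, with relative error $O(r^{1/16})$. That Gaussian has Fourier transform $k_i$, which proves \eqref{f1}.

For \eqref{f2}, use in addition the following identity, with $\zeta=\zeta_i$ and $u=1_A$:
$$\zeta(x)\zeta(y)|u(x)-u(y)|^2=|\zeta u(x)-\zeta u(y)|^2-(\zeta(x)-\zeta(y))(\zeta u^2(x)-\zeta u^2(y)).$$
The first term on the right gives the main term of \eqref{f2}. The Gaussian is even and has width at most $2^{\Lambda n}r$. Hence the second term, integrated and summed over $i$, is $O(2^{2\Lambda n}r^2r^{-1/4})=O(r^{3/2})$.

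Now take $f=f^n_\og$ and $t=r'$. Call $(i,\xi)$ \emph{slow} if $|D_i^{-T}\xi|<2^{\ld n}|\xi|$. If $(i,\xi)$ is not slow, then $k_i(\xi)\le e^{-\pi^2r^2|\xi|^2}$. In all cases $k_i(\xi)\le e^{-\pi^2r^4|\xi|^2}$, if $\delta$ is small. By \eqref{cov} and \eqref{dev}, the event that $G_n$ holds and a given $(i,\xi)$ is slow has conditional probability at most $2^{-\kappa n}$. Apply Markov's inequality to the two $\cF_0$-measurable weights
$$e^{-\pi^2r^4|\xi|^2}|\widehat{\zeta_i\rho}|^2\qquad\text{and}\qquad(1-e^{-\pi^2r^2|\xi|^2})|\widehat{\zeta_i1_A}|^2.$$
On $G_n$, outside an event of probability at most $2\cdot2^{-\kappa n/2}$, the slow pairs carry at most the fraction $2^{-\kappa n/2}$ of each weight. Comparing with \eqref{f1} and \eqref{f2} for the identity map gives \eqref{t1} and \eqref{t2}.
\end{proof}

\subsection{Conclusion of the proof of Theorem C(a)}

Fix a small $r_0$ and define
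$$n_0=0,\qquad r_k=2^{-\ld n_k}r_0,\qquad n_{k+1}=n_k+\lfloor\delta\log(1/r_k)\rfloor.$$
The $n_k$ grow geometrically. By the ergodic theorem, almost surely $\sigma^{n_k}\og\in G_{n_{k+1}-n_k}$ for all large $k$. By Borel--Cantelli, the conclusions of Lemma \ref{trans} therefore hold almost surely on the block $[n_k,n_{k+1})$ for all large $k$.

\emph{Absolute continuity.} Let $a=\min(a_0,\ep_0/4)$. The function $\log I_a(\nu_\og)$ is finite by Lemma \ref{riesz}, and it changes by a bounded amount under $\sigma$. So almost surely $I_a(\nu_{\sigma^n\og})=2^{o(n)}$. Since $q_r\le Cr^{-a}I_a$, inequality \eqref{t1} gives
$$q_{r_{k+1}}(\nu_{\sigma^{n_{k+1}}\og})\le(1+r_k^{\ep_0})\,q_{r_k}(\nu_{\sigma^{n_k}\og})+r_k^{\ep_0/4}$$
for all large $k$. Thus $q_{r_k}(\nu_{\sigma^{n_k}\og})$ is almost surely bounded. By stationarity the sequence $q_{r_k}(\nu_\og)$ is tight, so its lower limit is finite almost surely. Along a subsequence, the mollifications of $\nu_\og$ at scale $r_k$ are then bounded in $L^2(m)$. Hence $\nu_\og=u_\og m$ for some density $u_\og$.

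\emph{The density is constant.} For $t>0$ let $A_\og=\{u_\og>t\}$. This set is $\cF_0$-measurable, and $f_\og A_\og=A_{\sigma\og}$ up to a null set. So its volume is almost surely constant. Suppose that the volume lies in $(0,1)$.

Because $M$ is connected, every Borel set $A$ satisfies
$$\per_r(A)\ge C^{-1}r\,m(A)(1-m(A)).$$
Indeed, join two points by a minimizing geodesic, cut it into $O(1/r)$ equal pieces of length at most $r$, and integrate the triangle inequality for $1_A$ using the invariance of Liouville measure. So the additive error in \eqref{t2} is a relative error of size $O(r^{1/2})$. Writing $\Pi_k=\per_{r_k}(A_{\sigma^{n_k}\og})>0$, we obtain
$$\Pi_{k+1}\ge(1-r_k^{\ep_0}-Cr_k^{1/2})\,\Pi_k$$
for all large $k$. Thus $\inf_k\Pi_k>0$ almost surely. But $\per_r(A)\to0$ as $r\to0$ for every Borel set $A$, so $\Pi_k\to0$ in probability by stationarity.

This contradiction shows that every $A_\og$ is null or conull. Hence $\nu_\og=m$. \qed

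\section{Equidistribution and orbit closures}\label{equi}

\begin{proof}[Proof of Theorem C(b)]
By ergodicity, a finite stationary set has constant cardinality. Intersections and differences of such sets are stationary or empty. So every finite stationary set is a finite union of minimal ones, and distinct minimal ones are almost surely disjoint.

Let $X,X'$ be distinct minimal sets with at most $k$ points. Applying \eqref{pair} to their uniform measures gives, for any $K$,
$$P\big(\dist(X_\og,X'_\og)<\ep\big)\le P(\Xi>K)+Kk^2\ep^{a_0}.$$
Hence these sets are uniformly separated in the space of random compact sets with the metric of convergence in probability. That space is separable, so there are at most countably many.

For any stationary family, the list of weights of its atoms is $\sigma$-invariant, hence constant. The atoms of a given weight form a finite stationary set. The nonatomic part is a multiple of $m$ by Theorem C(a).
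\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\Omega_x$ be the event that $x\in X_\og$ for some finite stationary set $X$. Each $X$ defines an $F$-invariant probability measure on $\Omega\times M$. Applying the ergodic theorem to $\Omega\times\{x\}$ shows that (ii) holds almost everywhere on $\Omega_x$. If $P(\Omega_x)>0$, then $x$ is an atom of the marginal on $M$ of one of these countably many measures. So this happens for at most countably many $x$. It remains to prove (i) almost everywhere outside $\Omega_x$.

For almost every $\og$, any limit point $\bar\nu$ of $\frac1n\sum_{k<n}\delta_{F^k(\og,x)}$ is $F$-invariant with marginal $P$. Let $g$ be a continuous function of finitely many letters, and let $h$ be a continuous function of the past and of the point in $M$. Since $x_k$ is $\cF_k$-measurable, the sum
$$\sum_{k<n}\big(g-\E[g|\cF_0]\big)(\sigma^k\og)\,h(\sigma^k\og,x_k)$$
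splits into finitely many martingales with bounded increments. It is therefore $o(n)$ almost surely. Approximating $\E[g|\cF_0]$ in $L^1(P)$ by continuous functions, we get $\int gh\,d\bar\nu=\int\E[g|\cF_0]\,h\,d\bar\nu$. Let $g$ and $h$ run over countable dense sets. We conclude that the fiber measures of $\bar\nu$ form a stationary family.

By Theorem C, it suffices to show that $\bar\nu$ gives no mass to the graph of any finite stationary set $X$. Outside $\Omega_x$, apply Lemma \ref{pairs} and Lemma \ref{rec}(b) to $x$ and each point of $X_\og$. Almost surely, the upper density $\beta(r)$ of the times with $\dist(x_k,X_{\sigma^k\og})<r$ tends to zero with $r$.

By Lusin's theorem, $X$ is continuous on a compact set $\Omega'$ of measure at least $1-\ep$. The complement of $\{(\og',y):\og'\in\Omega',\ \dist(y,X_{\og'})\ge r\}$ is open and contains the graph of $X$. By the ergodic theorem, its $\bar\nu$-measure is at most $\ep+\beta(r)$. Let $r$ and $\ep$ tend to zero.
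\end{proof}

\begin{proof}[Proof of Theorem E]
We may assume $N=1$, by grouping letters into blocks and treating each residue class modulo $N$ separately, conditionally on the initial letters. Let $p_n$ be the conditional law of $\og_n$ given the earlier letters, and let $\nu_n=(f^n_\og)_*\rho$. Consider the enlarged letters
$$\tilde\og_n=(\og_n,p_{n+1},\nu_{n+1}).$$
They lie in a compact alphabet and depend only on $\og_0,\dots,\og_n$. Let $\tilde P$ be a limit point of the empirical measures of the shifts of $\tilde\og$. It is a shift-invariant measure on two-sided sequences, and $p_0,\nu_0$ are coordinates of its past. For almost every $\og$, every such $\tilde P$ has the following properties.
\begin{itemize}
\item Given the past, the letter $\og_0$ has law $p_0$. This follows from the law of large numbers for martingales, as in the preceding proof.
\item Almost surely, $\nu_1=(f_{\og_0})_*\nu_0$, and $\int\log J(f_\alpha,V)\,dp_0(\alpha)\ge c$ for all proper $V$. These are closed conditions.
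\item Almost surely, $\nu_0$ has no atoms. Indeed, the first assertion of Lemma \ref{pairs} and Lemma \ref{rec}(b) hold here with a constant $\psi>0$, and in that case their proofs do not use stationarity. Integrating over $(x,y)$ with law $\rho\times\rho$ shows that $\nu_0\times\nu_0$ gives no mass to the diagonal.
\end{itemize}
Invariant functions are measurable with respect to the past, so almost every ergodic component of $\tilde P$ has the same properties. Theorem C(a) gives $\nu_0=m$. Hence $\nu_n\to m$ in density.

Apply this to the normalized restrictions of $\rho$ to the sets of a countable generating algebra. By approximation, for almost every $\og$ it holds for the restriction to every Borel set of positive measure. So the set of points whose orbit misses a given nonempty open set is $\rho$-null. It follows that the Borel set of points whose orbit fails to be dense with positive probability is null for every nonatomic $\rho$. Such a set is countable.
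\end{proof}

\begin{corollary}\label{iid}
Let $p$ be a compactly supported probability measure on $\Diff^2_m(M)$ such that $p^\Z$ is uniformly expanding. Then $m$ is the only nonatomic $p$-stationary measure. Every point with infinite orbit under the semigroup generated by $\supp p$ equidistributes almost surely.
\end{corollary}

\begin{proof}
Let $\nu$ be nonatomic and stationary. By martingale convergence, $\nu_\og=\lim(f^n_{\sigma^{-n}\og})_*\nu$ is a stationary family with mean $\nu$. The measure $\int\nu_\og\times\nu_\og\,dP$ is the limit of the laws of $(x_n,y_n)$, where $(x,y)$ has law $\nu\times\nu$. By Lemma \ref{pairs} and Lemma \ref{rec}(a), it gives no mass to the diagonal. So $\nu_\og=m$ and $\nu=m$.

If alternative (ii) of Theorem D has positive probability, then $x$ is an atom of every limit point of $\frac1n\sum_{k<n}p^{*k}*\delta_x$. Such a limit is stationary. The atoms of maximal weight of a stationary measure form a finite invariant set. Removing them repeatedly shows that every atom has finite orbit.
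\end{proof}

\section{Verification of uniform expansion}\label{ver}

By Theorem D, part (a) of Theorems A and B follows once $P$ is shown to be uniformly expanding, because alternative (ii) makes $x$ periodic. Part (b) then follows from the variational principle.

\begin{proof}[Proof of Theorem B]
By compactness, there are $N$ and $c>0$ such that the average of $\log J(f^N_\og,V)$ over all words is at least $c$ for every proper $V$. The conditional law of $(\og_0,\dots,\og_{N-1})$ given $\cF_0$ has mean entropy $Nh(P)$. By Pinsker's inequality, its mean total variation distance from the uniform law is $O(\sqrt{N(\log|\cA|-h(P))})$. Therefore
$$\int\Phi_N\,dP\ge c-C_N\sqrt{\log|\cA|-h(P)}.$$
This is positive when $h(P)$ is close enough to $\log|\cA|$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\cC$ be the cone of vectors with slope in $[-2,-1/2]$. The cones $A_0^{-1}\cC$ and $A_1^{-1}\cC$ consist of the slopes in $[-5/3,-4/3]$ and in $[-3/4,-3/5]$, so they are disjoint. Each $A_i$ maps the closure of the complement of $\cC$ into $\{v_1v_2\ge0\}$. It maps the nonzero vectors of the latter cone into its interior, and at least doubles their $\ell^1$ norm. So for $f_0,f_1$ close enough to $A_0,A_1$ in the $C^1$ topology:
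\begin{itemize}
\item at most one of $Df_0,Df_1$ maps a given nonzero vector into $\cC$;
\item a vector outside $\cC$ enters $\{v_1v_2>0\}$ within two steps, and afterwards its $\ell^1$ norm grows by a factor at least $3/2$ at each step.
\end{itemize}

Given a nonzero vector $v$, there is therefore at most one word of length $k$ along which all the successive images of $v$ lie in $\cC$. Let $\beta_k(\og)$ be the largest conditional probability, given $\cF_0$, of a word of length $k$. For $N>k+2$,
$$\Phi_N\ge(N-k-2)\log\tfrac32-\Lambda(k+2)-1-(\Lambda+1)N\beta_k.$$

By the ergodic theorem applied to the information function, almost surely
$$-\frac1k\log P(\og_0,\dots,\og_{k-1}\mid\cF_0)\to h(P)>0.$$
So the conditional law of the future has no atoms, and $\beta_k\to0$ almost surely. Choose $k$ with $(\Lambda+1)\int\beta_k\,dP<\frac12\log\frac32$, and then choose $N$ large. We obtain $\int\Phi_N\,dP>0$.
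\end{proof}

\begin{thebibliography}{BEFR2}
\bibitem[BPS]{BPS} L. Barreira, Ya. Pesin, J. Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).
\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, preprint, 2025.
\bibitem[BEFR2]{BEFR2} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.
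\bibitem[BR]{BR} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem[C]{C} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, preprint, 2020.
\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem[DKK]{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).
\bibitem[EK]{EK} M. Einsiedler, A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[F]{F} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967).
\bibitem[H]{H} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.
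\bibitem[HS]{HS} M. Hochman, P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. 202 (2015).
\bibitem[Ho]{Ho} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. 91 (1995).
\bibitem[MP]{MP} P. M\"orters, D. Preiss, \emph{Tangent measure distributions of fractal measures}, Math. Ann. 312 (1998).
\bibitem[PS]{PS} R. Prohaska, C. Sert, \emph{Markov random walks on homogeneous spaces and Diophantine approximation on fractals}, arXiv:1907.08090.
\bibitem[R]{R} D. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990).
\end{thebibliography}

\end{document}
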